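# Écalle–Voronin invariants and the formal principle for curves of genus at least two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a compact curve of genus at least two in a complex surface, with zero self-intersection and finite Ueda type. We prove that every formal isomorphism of its neighbourhood converges, unless a finite cover of the neighbourhood is formally the suspension of a parabolic germ. For these suspensions, the Écalle–Voronin invariants do make Grauert's formal principle fail. No arithmetic condition on the normal bundle is needed. The proof determines when the Borel transform of a formal isomorphism can have a singularity, and shows that the isomorphism converges when it has none.

## 1. Late terms of Gevrey series

This section sets up a calculus for the high-order coefficients of a divergent series. Section 2 applies it to neighbourhoods of curves, and the main result is Theorem 3. The letters $C,c$ denote positive constants which may change from line to line.

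Fix an integer $k\ge1$. We use a variable $x$ in the unit disc $\mathbb D$, a variable $y$ near $0$, and $z=y^{-k}$. A *series* is a formal sum $\varphi=\sum_{m\ge0}\varphi_m(x)y^m$ with scalar or vector coefficients holomorphic on $\mathbb D$. Its Borel transform is
$$\sum_{m\ge1}\varphi_m(x)\,\frac{\zeta^{m/k-1}}{\Gamma(m/k)} .$$
Its *Borel radius* over a disc $D\Subset\mathbb D$ is the number $L\in[0,\infty]$ given by $1/L=\limsup\big(\|\varphi_m\|_D/\Gamma(m/k)\big)^{k/m}$, where $\|\cdot\|_D$ is the sup norm.

**Definition 1.** Fix $L\in(0,\infty)$.

- A *scale* is a positive sequence $E$ with $E_m/E_{m-1}\sim(m/kL)^{1/k}$. We write $\varphi=O(E)$ if $\|\varphi_m\|_D=O(E_m)$ for every $D\Subset\mathbb D$, and similarly $\varphi=o(E)$.
- The scale $E^{[n]}$ is given by $E^{[n]}_m=E_{m-n}$ for large $m$. Thus $\varphi=O(E)$ if and only if $y^n\varphi=O(E^{[n]})$, and $E^{[1]}=o(E)$. Convergent series are $o(E)$.
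- Let $\varphi=O(E)$ and $m_i\to\infty$. After extraction, the limits $u_j=\lim_i\varphi_{m_i+kj}/E_{m_i+kj}$ exist locally uniformly for all $j\in\mathbb Z$. The sequence $u=(u_j)$ is the *profile* of $\varphi$ along $(m_i)$. It is locally bounded, uniformly in $j$.
- On sequences we put $(Zu)_j=Lu_{j-1}$. For $|\omega|=L$, the sequence $\mathbf e_\omega=((L/\omega)^j)_j$ satisfies $Z\mathbf e_\omega=\omega\mathbf e_\omega$.

**Definition 2.** A germ of holomorphic map $g$ along $\mathbb D\times\{0\}$ is *asymptotically affine* if
$$g^h:=x\circ g=\gamma x+O(y),\qquad y\circ g=\chi y+O(y^{k+1}),$$
with $\gamma\in\operatorname{Aut}\mathbb D$ and $|\chi|=1$. Then $g^v:=z\circ g=tz+a(x)+O(y)$ with $t=\chi^{-k}$.

Sums, differences and Jacobian matrices $Dg$ of such maps are always taken in the components $(x,z)$. The entries of $Dg$ are holomorphic in $(x,y)$.

**Lemma 1.** *Let $E$ be a scale and let $v_m\ge0$ satisfy $\limsup(v_m/E_m)^{1/m}\le1$.*

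(a) *If $v\ne O(E)$, there is a scale $E'$ with $E=o(E')$, $v=O(E')$ and $v\ne o(E')$.*

(b) *If the upper limit equals $1$, there is a scale $E'$ with $v=O(E')$ and $v\neq o(E')$.*

*Proof.* Put $l_m=\log(v_m/E_m)$. For (a), let $h$ be the least concave majorant of $\max(l,0)$. It is unbounded and its increments tend to $0$. So it is not eventually affine, and it equals $l$ infinitely often. Take $E'=Ee^h$.

For (b), choose a subsequence on which $l_m=o(m)$, and a concave sequence $h\ge0$ with $h_m=o(m)$ and $h_m\ge|l_m|+\sqrt m$ on that subsequence. Apply (a) to the scale $Ee^{-h}$. ∎

**Lemma 2.** *Let $\varphi=O(E)$ have profile $u$ along $(m_i)$.*

(i) *If $b(x,y)$ is holomorphic, then $b\varphi=b(x,0)\varphi+O(E^{[1]})$. The series $\partial_x\varphi$ and $\partial_z\varphi$ are $O(E)$, with profiles $\partial_xu$ and $-Zu$.*

(ii) *If $g$ is asymptotically affine, then $\varphi\circ g=O(E)$. If $\chi^{m_i}\to\beta$, its profile is $e^{-aZ/t}\big((\beta t^{-j}u_j\circ\gamma)_j\big)$.*

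(iii) *If $\tilde g=g+y^n\kappa(x)+O(y^{n+1})$ with $n\ge1$, then*
$$\varphi\circ\tilde g=\varphi\circ g+y^n\kappa^h\,(\partial_x\varphi)\circ g+y^n\kappa^v\,(\partial_z\varphi)\circ g+O(E^{[n+1]}).$$

(iv) *Let $\varphi=O(y^K)$ with $K\ge1$, and let $Q(x,y,w)$ be holomorphic near $y=0$, $w=0$. Then $Q(x,y,\varphi)=O(E)$. If $Q$ and $\partial_wQ$ are $O(y^K)$ at $w=0$, then $Q(x,y,\varphi)=O(E^{[K]})$.*

*All these bounds are local in $x$.*

*Proof.* The inequality $m!/(m-l)!\ge(m/e)^l$ gives $E_{m-l}\le(Cm^{-1/k})^lE_m$. Together with $\partial_zy^m=-\frac mky^{m+k}$, this yields (i).

On the circle $|y|=Tm^{-1/k}$, the powers $(y\circ g/y)^{m-l}$, $0\le l\le m$, are bounded by a constant $C_T$. This holds for any $T$ if $m$ is large, and for all $m\ge 1$ if $T$ is small. By Cauchy's inequality, the contribution of $\varphi_{m-l}y^{m-l}$ to $(\varphi\circ g)_m$ is at most
$$C_T\,(m^{1/k}/T)^l\,\|\varphi_{m-l}\|,\tag{1}$$
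where the norm is taken near $\gamma x$. For large $T$ this is $O(2^{-l}E_m)$, so we may pass to the limit term by term. With $y=(kL/m)^{1/k}\sigma$, the function $(y\circ g/\chi y)^{m-l}$ tends to $\exp(-aL\sigma^k/t)$. This proves (ii). The bound is uniform over the maps $g+s(\tilde g-g)$, $0\le s\le1$, so Taylor's formula gives (iii).

Let $\epsilon>0$. For $l\le m/2$ and $m$ large,
$$E_lE_{m-l}/E_m\le C(1+\epsilon)^l\tbinom ml^{-1/k}\le C(1+\epsilon)^l2^{-l/k}.$$
So, for any scale, the series which are $O(E)$ over a given disc form a Banach algebra, in which the norm of $y^n$ decreases faster than any geometric sequence. Write $\varphi=y^K\tilde\varphi$ with $\tilde\varphi=O(E^{[-K]})$. The terms of $Q$ of degree at least two in $w$ give $y^{2K}$ times a sum which converges in the algebra $O(E^{[-K]})$. They are therefore $O(E^{[K]})$. The other terms are covered by (i). ∎

## 2. The singular structure of the Borel transform of a formal isomorphism

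Let $S=\mathbb D/\Pi$ be a compact Riemann surface of genus at least two. Let it be embedded in a smooth complex surface $U$, regarded as a germ along $S$. A *formal isomorphism* between two such neighbourhoods is an isomorphism of their formal completions along the curves. One says that $U$ satisfies the *formal principle* if every neighbourhood formally isomorphic to $U$ is biholomorphic to $U$.

Assume $S\cdot S=0$. The normal bundle $N$ is then given by a unitary character $\chi$ of $\Pi$. A Stein submanifold has a neighbourhood biholomorphic to a neighbourhood of the zero section of its normal bundle [Siu]. Hence the universal cover of $U$ has coordinates $(x,y)$ along $\mathbb D=\{y=0\}$ in which the deck transformations $g_\gamma$ satisfy $y\circ g_\gamma=\chi_\gamma y+O(y^2)$.

Suppose that $y\circ g_\gamma=\chi_\gamma y+O(y^{k+1})$ for all $\gamma$. The $g_\gamma$ are then asymptotically affine, and their coefficients $a_\gamma$ form a cocycle. Its class lies in $H^1(S,N^{-k})$, and the coboundaries are the families $(h\circ\gamma-t_\gamma h)$ with $h$ holomorphic. If the class vanishes, $y$ can be improved so that $k$ increases. The neighbourhood has *finite Ueda type $k$* if one reaches a non-zero class [Ued]. We assume this from now on.

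**Proposition.** *The coordinates can be chosen so that*
$$g_\gamma^v=t_\gamma z+a_\gamma+P_\gamma(y)+O(y^{k+1}),\qquad a_\gamma=\bar A\circ\gamma-t_\gamma\bar A.\tag{2}$$
*Here the $a_\gamma$ are constants, the $P_\gamma\in y\,\mathbb C[y]$ do not depend on $x$, and $A$ is a non-constant holomorphic function with $A(0)=0$. The group*
$$\Omega=\{\omega\in\mathbb C:\ \operatorname{Im}(\omega a_\gamma)\in\pi\mathbb Z\ \text{ for all }\gamma\in\ker\chi\}$$
*is discrete, and $\Omega=\{0\}$ if $N$ has infinite order.*

*Proof.* By Hodge theory, a class in $H^1$ of a unitary flat line bundle is represented by an antiholomorphic form $d\bar A$. It is therefore represented by the constant cocycle of periods of that form. A change $z\mapsto z+h(x)$ thus normalises $a_\gamma$.

Let $1\le n\le k$ and suppose that the terms of order less than $n$ are constant. The coefficient $b_\gamma(x)$ of $y^n$ in $g_\gamma^v$ satisfies $b_{\gamma_1\gamma_2}=t_{\gamma_1} b_{\gamma_2}+\chi_{\gamma_2}^n\,b_{\gamma_1}\circ\gamma_2$. So $\chi_\gamma^{-n}b_\gamma$ is a cocycle for the character $t\chi^{-n}$, and a change $z\mapsto z+y^nh(x)$ makes it constant.

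Let $\Lambda=\{a_\gamma:\gamma\in\ker\chi\}$. If $\chi$ has finite order, $\Lambda$ is the period group of a non-zero antiholomorphic form on a compact curve. It spans $\mathbb C$ over $\mathbb R$, so $\Omega$ is discrete.

If $\chi$ has infinite order, $\Lambda$ is invariant under the dense group of rotations $\{t_\gamma\}$. Moreover $\Lambda\neq\{0\}$. Otherwise the maps $z\mapsto t_\gamma z+a_\gamma$ would commute and have a common fixed point, and $(a_\gamma)$ would be a coboundary. Hence $\Omega=\{0\}$. ∎

Let $\hat H$ be a formal isomorphism from $U$ to a neighbourhood $U'$ with deck transformations $g'_\gamma$. We identify the two curves by $\hat H$ and put $K=2k+2$. After changing the coordinates of $U'$ by a truncation of $\hat H$, we have $\hat H=(x,z)+\varphi$ with $\varphi=(\varphi^h,\varphi^v)=O(y^K)$, and $g'_\gamma-g_\gamma=O(y^K)$. The relations $\hat H\circ g_\gamma=g'_\gamma\circ\hat H$ become
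$$\delta_\gamma\varphi:=\varphi\circ g_\gamma-Dg_\gamma\,\varphi=Q_\gamma(x,y,\varphi),\qquad\gamma\in\Pi,\tag{3}$$
where $Q_\gamma(x,y,w)=g'_\gamma((x,z)+w)-g_\gamma-Dg_\gamma w$. The function $Q_\gamma$ is holomorphic, and both $Q_\gamma$ and $\partial_wQ_\gamma$ are $O(y^K)$ at $w=0$.

Fix discs $0\in D_0\Subset D_1\Subset D_2\Subset\mathbb D$ with $\Pi\cdot D_0=\mathbb D$. Let $L$ be the Borel radius of $\varphi$ over $D_2$.

Finally, let $f\neq\mathrm{id}$ be a holomorphic germ tangent to the identity at $0\in\mathbb C$, and let $\nu:\Pi\to\mathbb Z$ be a surjective homomorphism. The *parabolic suspension* $U_{f,\nu}$ is the neighbourhood with deck transformations $(x,y)\mapsto(\gamma x,f^{\nu_\gamma}(y))$. It has Ueda type $k$ if $f(y)-y$ vanishes to order $k+1$.

**Theorem 1.** *The Borel radius $L$ is positive. If it is finite, then $L=|\omega|$ for some $\omega\in\Omega$, the bundle $N$ has finite order, and the finite cover of $U$ defined by $\ker\chi$ is formally isomorphic to a parabolic suspension.*

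**Theorem 2.** *If $L=\infty$, then $\hat H$ converges.*

**Theorem 3.** *Let $U$ be a neighbourhood of a curve of genus at least two, with zero self-intersection and finite Ueda type.*

- *Every formal isomorphism from $U$ to another neighbourhood converges, unless $N$ has finite order, $\Omega\ne\{0\}$, and the cover defined by $\ker\chi$ is formally isomorphic to a parabolic suspension.*
- *If $N$ is trivial, $U$ satisfies the formal principle if and only if it is not formally isomorphic to a parabolic suspension.*
- *For any $N$, the formal principle holds for $U$ and all its finite unramified covers if and only if none of them is formally isomorphic to a parabolic suspension.*

*Remark 1.* For curves in surfaces, the formal principle is classical when $S\cdot S<0$ [Gra] and when $S\cdot S>0$ [CG], [Hir]. For $S\cdot S=0$, Arnold [Arn] found counterexamples of infinite Ueda type, caused by small divisors. In genus one, the formal classification is due to Loray, Thom and Touzet [LTT], and Loray, Touzet and Voronin [LTV] found moduli of Écalle–Voronin type for neighbourhoods of finite type.

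In higher genus, Thom [Tho] gave a formal classification for trivial $N$, and an analytic one for neighbourhoods equipped with two foliations. Pereira and Thom [PT] studied the formal principle for curves in projective surfaces. As far as we know, the convergence problem for general neighbourhoods of finite type was open. In genus at least two this is the generic case, since $H^1(S,N^{-k})\neq0$ for every $k$.

*Remark 2.* For a simple parabolic germ, Dudko and Sauzin [DS], following Écalle [Eca], read the invariants in the singularities of a Borel transform at the zeros of $e^\zeta-1$. Here the Borel plane is the line spanned by the Ueda class, and $\Omega$ replaces $2\pi i\mathbb Z$. Multiplication by $e^\zeta-1$ is replaced by the operator $\bar\partial+\zeta\,d\bar A$, which is never surjective in genus at least two. So solutions cannot be built by iteration as in [DS], and we estimate a given formal solution instead.

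*Remark 3.* We do not treat infinite Ueda type. In the exceptional case, we do not determine the full moduli space, and for non-trivial $N$ we prove the failure of the formal principle only on the cover.

The following complement is elementary and essentially known.

**Addendum to Theorem 3.** *There is a formal (respectively convergent) isomorphism $U_{f,\nu}\to U_{\tilde f,\nu}$ inducing the identity on $S$ if and only if $f$ and $\tilde f$ are formally (respectively analytically) conjugate. The formal class of $U_{f,\nu}$ contains uncountably many analytic classes.*

*Proof of the Addendum.* A conjugacy clearly gives an isomorphism. Conversely, lift an isomorphism to $(x+\sum_{m\ge1} h_my^m,\sum_{m\ge1} Y_my^m)$. The first non-zero $h_m$ would be a holomorphic vector field on $S$, so all the $h_m$ vanish.

Suppose that $Y_m$ is the first non-constant coefficient. Then $Y_m\circ\gamma-Y_m$ is a constant which depends only on $\nu_\gamma$, additively. The periods of the holomorphic form $dY_m$ thus lie on a real line, which forces $dY_m=0$. So all the $Y_m$ are constant, and $\sum Y_my^m$ conjugates $f$ to $\tilde f$.

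The last claim follows because $\operatorname{Aut}S$ is finite and each formal class of parabolic germs contains uncountably many analytic classes [Eca], [Vor]. ∎

*Theorems 1 and 2 imply Theorem 3.* The first statement is immediate. Finite covers of $U$ have finite type, because $d\bar A$ remains a non-zero harmonic form. The first statement therefore applies to them, and the Addendum gives the converse implications. ∎

*Proof of Theorem 1.* Write $\|h\|=\|h\|_{D_2}$. For a family $b=(b_\gamma)$, let $\|b\|$ be the supremum of $|b_\gamma|$ on $D_2\cap\gamma^{-1}D_0$, over all $\gamma$. Only finitely many of these sets are non-empty, and they cover $D_2$. For a unitary character $\beta$, put $\Delta_\beta h=(\beta_\gamma h\circ\gamma-h)_\gamma$.

**Step 1: the Borel radius is positive.** When $N^m$ is close to the trivial bundle, the equation of order $m$ has a small divisor. Part (c) of the next lemma removes it, by using the equation of order $m+k$.

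**Lemma 3.** *Uniformly for $\beta$ in the closure of $\{\chi^m\}$, and for all bounded holomorphic $h,\tilde h$ on $D_2$:*

(a) $\|h\|\le C\|(\beta_\gamma h\circ\gamma-\gamma'h)_\gamma\|$;

(b) $\|h'\|_{D_1}\le C\|\Delta_\beta h\|$;

(c) $\|h\|\le C\|\Delta_\beta h\|+C\|\Delta_{\beta/t}\tilde h-(\beta_\gamma a_\gamma t_\gamma^{-1}h\circ\gamma)_\gamma\|$.

*Proof.* If (a) fails, take a sequence with $\|h_i\|=1$, $\beta_i\to\beta$ and right-hand side tending to $0$. A subsequence converges uniformly on $D_0$, hence on $D_2$ by the approximate relations. The limit defines a non-zero holomorphic section of a line bundle of negative degree on $S$, which is impossible.

For (b), take $\theta\in C_c^\infty(D_0)$ with $\sum\theta\circ\gamma=1$. The function $F=\sum\beta_\gamma(\theta h)\circ\gamma$ is a smooth section of a unitary flat bundle. On $D_2$, both $F-h$ and $\bar\partial F$ are bounded by $C\|\Delta_\beta h\|$. By Stokes' formula, $\partial F$ and $\bar\partial F$ have the same $L^2$ norm on $S$. The inequalities of Poincaré and Cauchy give (b).

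If (c) fails, the argument for (a) shows that $\beta_i\to1$ and that $h_i$ tends to a constant $h\ne0$. If $t\neq1$, the same argument shows that the $\tilde h_i$ are bounded. If $t=1$, then $\chi$ has finite order, so $\beta_i=1$ for large $i$, and the $\tilde h_i$ are bounded once $\tilde h_i(0)$ is subtracted. In both cases a limit satisfies $\tilde h\circ\gamma-t_\gamma\tilde h=h\,a_\gamma$, and it extends to $\mathbb D$ by these relations. Thus the Ueda class vanishes, a contradiction. ∎

Let $R$ be large, $\epsilon=R^{-k-1}$ and $r_m=R^{-1}m^{-1/k}$. We prove by induction that $\|\varphi_m\|\le\epsilon r_m^{-m}$. The constants below do not depend on $R$ or $m$. Write $\varphi=\varphi^<+\varphi^\ge$, cutting at order $m$, and let $0\le j\le k$.

On $|y|\le r_m$ we have $|\varphi^<|\le\epsilon\sum_{l<m}(l/m)^{l/k}\le C\epsilon$. Hence $|Q_\gamma(x,y,\varphi^<)|\le C\epsilon^2$ there. Since $K>k$, the series $Q_\gamma(x,y,\varphi)$ and $Q_\gamma(x,y,\varphi^<)$ agree up to order $m+k$, so their coefficient of order $m+j$ is at most $C\epsilon^2r_m^{-m-j}$. By (1) with $T$ small,
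$$\|(\delta\varphi^<)_{m+j}\|\le Cm^{j/k}\epsilon r_m^{-m}\sum_{l\ge1}(C/R)^l .$$
Putting $\eta=R^{-1}\epsilon r_m^{-m}$, we deduce from (3) that
$$\|(\delta\varphi^\ge)_{m+j}\|\le Cm^{j/k}\eta,\qquad0\le j\le k.\tag{4}$$

By (2),
$$Dg_\gamma=\operatorname{diag}(\partial_xg^h_\gamma,\ t_\gamma)+O(y^{k+1}).\tag{5}$$
The case $j=0$ of (4) and Lemma 3(a) give $\|\varphi^h_m\|\le C\eta$. With $\beta=\chi^{m+k}$, the vertical component of $t_\gamma^{-1}(\delta_\gamma\varphi^\ge)_{m+j}$ equals
$$(\Delta_{\beta\chi^j}\varphi^v_{m+j})_\gamma-\mathbf 1_{j=k}\,\frac mk\,\beta_\gamma a_\gamma t_\gamma^{-1}\varphi^v_m\circ\gamma+O\Big(\sum_{l<j}\|(\varphi^v_{m+l})'\|_{D_1}\Big).$$
Using Lemma 3(b) for $j=0,\dots,k-1$ in turn, we get $\|(\varphi^v_{m+j})'\|_{D_1}\le Cm^{j/k}\eta$. Lemma 3(c), with $\tilde h=\frac km\varphi^v_{m+k}$, then gives $\|\varphi_m^v\|\le C\eta$. This closes the induction for large $R$, and $L>0$.

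**Step 2: the first singularities lie in $\Omega$.** Assume $L<\infty$, and put $\Omega_L=\{\omega\in\Omega:|\omega|=L\}$.

**Lemma 4.** *Let $\beta$ be a unitary character which is trivial on $\ker\chi$. Let $u=(u_j)_{j\in\mathbb Z}$ be a sequence of holomorphic functions on $\mathbb D$ with locally uniform polynomial growth in $j$. Suppose that*
$$e^{-a_\gamma Z/t_\gamma}\big((\beta_\gamma t_\gamma^{-j}u_j\circ\gamma)_j\big)=J_\gamma u\qquad\text{for all }\gamma\in\Pi.\tag{6}$$
*If $J_\gamma=\gamma'$, then $u=0$. If $J_\gamma=1$, then $u=\sum_{\omega\in\Omega_L}c_\omega e^{\bar\omega A}\mathbf e_\omega$ with constants $c_\omega$.*

*Proof.* Put $F=e^{-\bar AZ}u$ and $\alpha=dA$. By (2) and (6), $F_j\circ\gamma=\beta_\gamma^{-1}t_\gamma^jJ_\gamma F_j$. So $F_j$ is a smooth section of a unitary flat line bundle, tensored with $T_S$ in the first case. It satisfies
$$\bar\partial F_j=-L\bar\alpha F_{j-1}.$$

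In this proof, norms are $L^2$ norms on $S$ for the hyperbolic metric, and $\partial$ is the $(1,0)$ part of the Chern connection. We have $\|\bar\partial F_j\|^2=\|\partial F_j\|^2+\varkappa\|F_j\|^2$, where $\varkappa>0$ in the first case and $\varkappa=0$ in the second. Put $b_j=\|\alpha F_j\|^2$. Since $\alpha$ is holomorphic, Stokes' formula gives
$$Lb_j=-\langle\bar\partial F_{j+1},\bar\alpha F_j\rangle=\langle\alpha F_{j+1},\partial F_j\rangle .$$
By the Cauchy–Schwarz inequality,
$$L^2b_j^2\le b_{j+1}\big(L^2b_{j-1}-\varkappa\|F_j\|^2\big).$$

Suppose $u\ne0$. Then $(b_j)$ is positive and log-convex on $\mathbb Z$, with polynomial growth, so it is constant. It follows that $\varkappa=0$ and that $u$ is locally bounded uniformly in $j$. Equality holds in the Cauchy–Schwarz inequality, so $\partial F_j=L\alpha F_{j+1}$. This means that $u=\exp(AL^2Z^{-1})\,u(0)$.

Write $u_j(0)=\langle T,(L/\zeta)^j\rangle$ with $T$ a distribution on the circle $|\zeta|=L$. The operators $Z$ and $L^2Z^{-1}$ act on $T$ as multiplication by $\zeta$ and $\bar\zeta$. For $\gamma\in\ker\chi$, equation (6) becomes
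$$\big(e^{-2i\operatorname{Im}(\zeta a_\gamma)}-1\big)T=0.$$
So $T$ is supported in the finite set $\Omega_L$. Its Fourier coefficients are bounded, so it is a combination of Dirac masses. ∎

By Lemma 1(b), there is a scale $E$ such that $\|\varphi_m\|$ is $O(E_m)$ but not $o(E_m)$. The relations $\hat H=g_\gamma'^{-1}\circ\hat H\circ g_\gamma$ and Lemma 2 show that $\varphi=O(E)$ on every compact subset of $\mathbb D$.

Choose $(m_i)$ so that $\chi^{m_i}$ converges and $\varphi$ has a non-zero profile. By Lemma 2, the right-hand side of (3) is $o(E)$, and both components of the profile satisfy equations of the form (6). By Lemma 4 the profile is
$$\Big(0,\ \sum_{\omega\in\Omega_L}c_\omega e^{\bar\omega A}\mathbf e_\omega\Big).$$
Fix $\omega\in\Omega_L$ with $c_\omega\neq0$. By the Proposition, $N$ has finite order.

**Step 3: a singularity forces a suspension.** Replace $\Pi$ by $\ker\chi$, enlarging the discs $D_i$, so that $\chi=t=1$. Replace $z$ by $z-(\bar\omega/\omega)A$. The cocycle becomes $a_\gamma=2\pi i\nu_\gamma/\omega$, where $\nu:\Pi\to\mathbb Z$ is a non-zero homomorphism.

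By Lemma 2(ii), this change multiplies profiles by $e^{-(\bar\omega/\omega)AZ}$. Lemma 4 thus remains valid, with $e^{\bar\xi A}$ replaced for each $\xi\in\Omega_L$ by
$$s_\xi=e^{(\bar\xi-\bar\omega\xi/\omega)A}.$$
These functions satisfy $s_\xi\circ\gamma=e^{\xi a_\gamma}s_\xi$, $s_\xi(0)=1$ and $s_\omega=1$. Put $u=\sum_\xi c_\xi s_\xi\mathbf e_\xi$.

We first record the following property.

> $(*)$ For every $l$ there is a formal vector field $V=V^h\partial_x+V^v\partial_z=O(E)$, with profile $(0,u)$ along $(m_i)$, such that $\delta_\gamma V=O(E^{[l]})$ for all $\gamma$.

Indeed, let $H_0$ be the truncation of $\hat H$ below order $l$, and put $V=DH_0^{-1}(\hat H-H_0)$. By Lemma 2(iv),
$$(\hat H-H_0)\circ g_\gamma-(Dg'_\gamma\circ H_0)(\hat H-H_0)=O(E^{[l]}).$$
Differentiating $H_0\circ g_\gamma-g'_\gamma\circ H_0=O(y^l)$ and substituting gives $(*)$. By Lemma 2, the property is preserved by convergent changes of coordinates $(x,z)+O(y)$.

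We now show by induction on $n\ge1$ that, after such a change, there is a polynomial $p$ with $p(0)=1$ for which
$$g_\gamma=g^0_\gamma+O(y^n),\qquad\text{where}\quad g^0_\gamma=(\gamma x,\exp(a_\gamma X)),\quad X=p(y)\partial_z.\tag{7}$$
For $n=1$, take $p=1$. Assume (7), write $g_\gamma=g_\gamma^0+y^n\kappa_\gamma+O(y^{n+1})$, and take $V$ from $(*)$ with $l=n+k+1$.

For a locally bounded sequence $q=(q_j)$ of holomorphic functions, put
$$q^\natural=\lim\frac1J\sum_{j=1}^J(\omega/L)^jq_j.$$
The limit is taken along a subsequence of integers $J$, common to the finitely many sequences used below. We have $(Zq)^\natural=\omega q^\natural$, hence $(e^{-a_\gamma Z}q)^\natural=q^\natural$. Also $u^\natural=c_\omega$ and $(\partial_xu)^\natural=0$.

*The horizontal component.* Since $\partial_zg^h_\gamma=-\frac nky^{n+k}\kappa^h_\gamma+O(y^{n+k+1})$, we have
$$V^h\circ g_\gamma-(\partial_xg^h_\gamma)V^h=-\tfrac nk\,y^{n+k}\kappa^h_\gamma V^v+O(E^{[n+k+1]}).\tag{8}$$
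We claim that $V^h=O(E^{[n+k]})$. Equation (8) propagates such a bound from $D_2$ to all compact sets. If the bound fails on $D_2$, Lemma 1(a) provides a larger scale for which $V^h$ has a non-zero profile and the right-hand side of (8) is negligible. This contradicts Lemma 4.

Let $q$ be a profile of $y^{-n-k}V^h$ along a subsequence of $(m_i)$. From (8),
$$q^\natural\circ\gamma-\gamma'q^\natural=-\tfrac nk\,c_\omega\kappa^h_\gamma.$$
Hence $\kappa^h_\gamma=h_1\circ\gamma-\gamma'h_1$ for some holomorphic function $h_1$.

*The vertical component.* The form $dz/p$ is invariant under $g^0_\gamma$. Its pull-back by $g_\gamma$ differs from it by $O(y^n)\,dx+O(y^{n+k})\,dz$. So $v=V^v/p$ satisfies $v\circ g_\gamma-v=O(E^{[n+1]})$. By Lemma 2(iii),
$$v\circ g^0_\gamma-v=-y^n\kappa^h_\gamma\,(\partial_xv)\circ g^0_\gamma-y^n\kappa^v_\gamma\,(\partial_zv)\circ g^0_\gamma+O(E^{[n+1]}).\tag{9}$$

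Let $P(\zeta)=\prod_{\xi\in\Omega_L}(\zeta-\xi)$, and let $\ell_\xi(\zeta)=P(\zeta)/((\zeta-\xi)P'(\xi))$ be the Lagrange polynomials. With $v_0=v|_{x=0}$, put
$$d=P(-X)v_0,\qquad w=v-\sum_\xi s_\xi\,\ell_\xi(-X)v_0 .$$
Both series are $O(E)$, $d$ does not depend on $x$, and $w|_{x=0}=0$. Since $(X+\xi)\ell_\xi(-X)=-P(-X)/P'(\xi)$,
$$v\circ g^0_\gamma-v=w\circ g^0_\gamma-w-\sum_\xi\frac{s_\xi}{P'(\xi)}\int_0^{a_\gamma}e^{\tau\xi}\,d\circ\exp(\tau X)\,\mathrm d\tau.\tag{10}$$

We claim that $(w,d)=O(E^{[n]})$. If not, we obtain as above, for a larger scale, a non-zero profile $(\tilde w,\tilde d)$ for which the right-hand side of (10) has profile zero. The roots of $P$ have modulus $L$, so there is a numerical sequence $\tilde v_0$ of polynomial growth with $P(Z)\tilde v_0=\tilde d$. The computation leading to (10) shows that
$$\tilde v=\tilde w+\sum_\xi s_\xi\,\ell_\xi(Z)\tilde v_0$$
solves (6) with $J_\gamma=1$, and $\tilde v(0)=\tilde v_0$. By Lemma 4, $\tilde v$ is a combination of the $s_\xi\mathbf e_\xi$. Then $\tilde d=0$ and $\tilde w=0$, a contradiction.

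Let $(q,e)$ now be a profile of $y^{-n}(w,d)$ along a subsequence of $(m_i)$. Taking profiles in (9) and (10) and applying $\natural$, we get
$$q^\natural\circ\gamma-q^\natural-e^\natural\Big(\frac{a_\gamma}{P'(\omega)}+\sum_{\xi\neq\omega}\frac{s_\xi\circ\gamma-s_\xi}{(\xi-\omega)P'(\xi)}\Big)=\omega c_\omega\kappa^v_\gamma .$$
Hence $\kappa^v_\gamma=h_2\circ\gamma-h_2+\lambda a_\gamma$, with $h_2$ holomorphic and $\lambda\in\mathbb C$.

In the coordinates $(x,z)-y^n(h_1,h_2)$, and with $p+\lambda y^n$ in place of $p$, formula (7) holds at order $n+1$. This completes the induction.

The successive changes converge formally. In the limit, $g_\gamma=(\gamma x,\hat f^{\nu_\gamma}(y))$, where $\hat f\ne\mathrm{id}$ is a formal germ tangent to the identity. Replacing $\hat f$ by an iterate, we may assume that $\nu$ is surjective. Finally, $\hat f$ is formally conjugate to a convergent germ. ∎

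## 3. Formal isomorphisms with entire Borel transform

We first turn $\hat H$ into a deformation of the complex structure of $U$ which decays faster than any exponential in $|z|$. We then remove this deformation, using the fact that $S$ is a strongly pseudoconvex end of $U\setminus S$. The plurisubharmonic function is adapted from Ueda [Ued]. The use of a family of weights goes back to Hörmander [Hör], and the quadratic iteration is of the kind used by Webster [Web].

Norms on $U\setminus S$ are taken in the charts $D_2\times\{|z-z_0|<1\}$, whose transition maps have bounded derivatives of all orders. A smooth function of $(x,y)$ has bounded derivatives in these charts, and its derivatives in $z$ and $\bar z$ are $O(|y|^{k+1})$. We identify real $(1,1)$-forms with Hermitian forms.

**Lemma 5.** *If $L=\infty$, there is a smooth diffeomorphism $H:U\to U'$ with Taylor series $\hat H$ along $S$ and the following property. The pull-back by $H$ of the complex structure of $U'$ has a Beltrami form $\mu$ which is $O(e^{-\Lambda|z|})$ in $C^2$, for every $\Lambda>0$.*

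*Proof.* We have $\|\varphi_m\|^{1/m}=o(m^{1/k})$. Choose $r_m\to0$ with $mr_m^k\to\infty$ and $\|\varphi_m\|\le(8r_m)^{-m}$. Put $\tilde\varphi=\sum\theta(y/r_m)\varphi_my^m$, where $\theta$ is smooth, equal to $1$ on $|y|\le1$ and supported in $|y|\le2$. Each derivative of the $m$-th term is $O(2^{-m})$.

Given $\Lambda$ and a small $y_0\ne0$, let $n=\lfloor\Lambda|y_0|^{-k}\rfloor$. Then $r_m\ge3|y_0|$ for all $m<n$. So, on $|y|\le3|y_0|$, the function $\tilde\varphi$ agrees with the polynomial $\varphi^{<n}=\sum_{m<n}\varphi_my^m$ up to $O(2^{-n})$, with its derivatives, and this polynomial is uniformly small. It satisfies (3) modulo $y^n$. By the Schwarz lemma, it satisfies (3) up to $O((3/4)^n)$ on $|y|\le\frac32|y_0|$.

Thus $(x,z)+\tilde\varphi$ is holomorphic and equivariant up to errors which, with their derivatives, are $O(e^{-\Lambda|z|})$ for every $\Lambda$. Patching by a partition of unity gives $H$. ∎

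**Lemma 6.** *On $U\setminus S$, near $S$, there exist:*

(a) *a smooth section $s$ of the flat bundle defined by $t$, such that $s-z$ is smooth across $S$, equals $-\bar A$ on $S$, and $\partial\bar\partial s=O(|y|^{k+1})$;*

(b) *a Kähler metric $\varpi$ which is uniformly equivalent to $|dx|^2+|dz|^2$ and has bounded derivatives;*

(c) *a Hermitian metric on the tangent bundle, with the same uniformity, whose curvature is a non-positive $(1,1)$-form times an orthogonal projector, up to $O(|y|^{k+1})$.*

*Proof.* We use the coordinates (2). Averaging the functions $t_\gamma^{-1}z\circ g_\gamma$ with a partition of unity, and subtracting a smooth section, we get $s$ with the first two properties. Then $s_{x\bar x}=O(|y|)$, and the other components of $\partial\bar\partial s$ are $O(|y|^{k+1})$. Suppose that
$$s_{x\bar x}=\sum_{i+j=n}\theta_{ij}(x)y^i\bar y^j+O(|y|^{n+1}),\qquad1\le n\le k.$$

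Choose smooth coordinates $\check x=x+O(|y|)$ and $\check y=y+O(|y|^{k+1})$ in which $g_\gamma$ acts by $(\gamma,\chi_\gamma)$. Restrict the exact form $\partial\bar\partial s=d(\bar\partial s)$ to the surfaces $\check y=\mathrm{const}$, and expand in $\check y$ and its conjugate. This shows that each $\theta_{ij}\,dx\wedge d\bar x$ is an exact form on $S$, with values in a unitary flat bundle. By Hodge theory it equals $\partial\bar\partial v_{ij}$ for some section $v_{ij}$. Subtracting $\sum v_{ij}(\check x)\check y^i\bar{\check y}^j$ from $s$ increases $n$. This proves (a).

For (b), take a holomorphic disc transverse to $S$. The associated line bundle has a metric whose curvature $\Theta$ is positive on $T_S$. Since
$$\partial s=dz+O(|y|),\qquad\partial\bar s=-dA+O(|y|),\tag{11}$$
the form $\varpi=\Theta+i\partial\bar\partial|s|^2$ has the required properties.

For (c), average the pull-backs by the $g_\gamma$ of $e^{\phi}|dx|^2+|dz|^2$, where $e^\phi|dx|^2$ is the hyperbolic metric. By (5), the result is $e^{\tilde\phi}|dx|^2+|dz|^2+O(|y|^{k+1})$, with coefficients smooth in $(x,y)$ and $\tilde\phi=\phi+O(|y|)$. Up to $O(|y|^{k+1})$, its curvature is $-\tilde\phi_{x\bar x}|dx|^2$ times the projector onto $\partial_x$, and $\tilde\phi_{x\bar x}>0$. ∎

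*Proof of Theorem 2.* Put $\rho=|s|=|z|+O(1)$ and $\epsilon=1/(20k)$. By Lemma 5, we can choose a smooth function $F$, for large $\rho$, such that
$$F'\to\infty,\qquad1\le F'\le\rho^\epsilon,\qquad\rho^{-1-\epsilon}\le F''\le1,\qquad\mu=O(e^{-2F(\rho)})\ \text{ in }C^2 .$$

We also need bounded truncations of $F$. Take a smooth, compactly supported function $h$ on $[0,\infty)$ with $h(\tau)=\tau$ on $[0,1]$, $h\ge0$ and $|h'|\le1$. For large $M$, define $F_M$ by $F_M'=Mh(F'/M)$, with $F_M=F$ where $F'\le M$. Then $F_M$ is non-decreasing, $F_M\le F$ and $F_M''\ge-F''$. Moreover $F_M$ is bounded, because $F'\to\infty$. This is the point where $L=\infty$ is essential.

Let $\sigma$ be a smooth real function on $U$ with $\sigma_{x\bar x}>0$ at the zeros of $dA$ in $S$. Multiplying it by a small constant, we may assume that $\frac14|A'|^2+\kappa\,\sigma_{x\bar x}>0$ on $S$ for $1\le\kappa\le\frac32$. Put
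$$\psi=F(\rho)+\sigma\rho^{-1-\epsilon},\qquad\psi_M=F_M(\rho)+\sigma\rho^{-1-\epsilon},\qquad X_r=\{\psi>r\}.$$
We have $\rho\le C\psi$ and $|d\psi|\le C\psi^\epsilon$, and the volume of $\{\psi\le T\}$ is $O(T^2)$.

Let $0\le\tau\le\frac12$. As a function of $s\in\mathbb R^2$, $(F+\tau F_M)(|s|)$ has Hessian at least $\frac12\rho^{-1-\epsilon}$ and gradient at most $2\rho^\epsilon$. By (11) and Lemma 6(a),
$$i\partial\bar\partial(\psi+\tau\psi_M)\ge\rho^{-1-\epsilon}\Big(\tfrac14|dz|^2+\big(\tfrac14|A'|^2+(1+\tau)\sigma_{x\bar x}\big)|dx|^2-o(1)\varpi\Big)\ge c\rho^{-1-\epsilon}\varpi$$
for large $\rho$, uniformly in $M$ and $\tau$. Here we used $2\epsilon<1/k$.

From now on $r\ge r_0$ with $r_0$ large, $\lambda\ge1$, and
$$b=r^{3/4}\lambda^{-1/4},\qquad w_\tau=\lambda(\psi-r)+\tau\lambda(\psi_M-r-2b).$$
Constants do not depend on $r,\lambda,M,\tau$. We multiply the metric of Lemma 6(c) by $e^{2w_\tau}$.

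We use the Bochner–Kodaira–Nakano inequality on a Kähler manifold [Dem, Ch. VII]: for compactly supported forms $u$ with values in a Hermitian holomorphic bundle of curvature $i\Theta$,
$$\|\bar\partial u\|^2+\|\bar\partial^*u\|^2\ge\langle[i\Theta,\Lambda]u,u\rangle.$$
On a surface, a scalar curvature form with eigenvalues $-\kappa_1,-\kappa_2\le0$ contributes at least $\min(\kappa_1,\kappa_2)|u|^2$ in bidegrees $(0,0)$ and $(0,1)$. The error $O(\rho^{-1-1/k})$ in Lemma 6(c) is negligible against $\rho^{-1-\epsilon}$. So, for forms of these bidegrees with values in the tangent bundle,
$$\lambda\int\psi^{-1-\epsilon}|u|^2e^{2w_\tau}\le C\int\big(|\bar\partial u|^2+|\bar\partial^*_{w_\tau}u|^2\big)e^{2w_\tau}.\tag{12}$$
The metric $\varpi$ is complete towards $S$. Hence (12) extends to forms on $X_r$ which vanish near $\partial X_r$ and for which $u$, $\bar\partial u$ and $\bar\partial^*_{w_\tau}u$ are square integrable.

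Say that an integrable Beltrami form $\mu$ on $X_r$ is *$(\lambda,r)$-small* if
$$\|\psi^2e^{\lambda(\psi-r)}\mu\|_{C^{1,1/2}(X_r)}\le1.$$
Integrability means that $\bar\partial\mu+\frac12[\mu,\mu]=0$.

**Lemma 7.** *Let $\mu$ be $(\lambda,r)$-small. There is an embedding $\Phi:X_{r+5b}\to X_r$, which differs from the identity by $O(e^{-\lambda(\psi-r)/2})$ in $C^{2,1/2}$ and sends the complex structure $\mu$ to a $(\frac54\lambda,\,r+12b)$-small one.*

*Proof.* For fixed $M$, the norms of the spaces $L^2(X_r,e^{2w_\tau})$ are equivalent. Let $\mathcal V$ be the closure in these spaces of the forms $\bar\partial V$, where $V$ is a smooth vector field with compact support in $X_r$. Let $\eta_\tau$ be the element of $\mu+\mathcal V$ of least norm for the weight $w_\tau$, and let $I(\tau)$ be its squared norm. Then
$$\bar\partial\eta_\tau=\bar\partial\mu,\qquad\bar\partial^*_{w_\tau}\eta_\tau=0,\qquad I(0)\le C.$$
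We show that $\eta_\tau$ is concentrated in the layer $Y=\{r<\psi\le r+b\}$, where $w_\tau$ decreases with $\tau$.

Apply (12) to $u=\min(\psi,T)^2\min(1,(\psi-r)/b)\,\eta_\tau$, which is allowed by approximation. The squared gradient of the scalar factor is at most $Cr^{4+2\epsilon}b^{-2}$ on $Y$. On $\{r+b<\psi<T\}$ it is at most $C\psi^{2+2\epsilon}$, and this term is absorbed by the left-hand side. Let $T\to\infty$ and use $\psi^{3-\epsilon}\ge r^{2-\epsilon}\psi$. We obtain
$$\lambda\int_{X_{r+b}}\psi|\eta_\tau|^2e^{2w_\tau}\le\frac{Cr^{2+3\epsilon}}{b^2}\int_Y|\eta_\tau|^2e^{2w_\tau}+C\int\psi^4|\bar\partial\mu|^2e^{2w_\tau}.$$
Since $\lambda b^3\ge r^{9/4}$, the first coefficient on the right is at most $\lambda b$. Since $\bar\partial\mu$ is quadratic in $\mu$ and $w_\tau\le\frac32w_0$, the last term is at most $(\lambda r)^C$.

The function $I$ is Lipschitz, and $\psi_M-r-2b\le-b$ on $Y$. By minimality, almost everywhere,
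$$I'(\tau)\le2\lambda\int(\psi_M-r-2b)|\eta_\tau|^2e^{2w_\tau}\le2(\lambda r)^C.$$
Thus $I(\frac12)\le(\lambda r)^C$, uniformly in $M$.

As $M\to\infty$, a weak limit $\eta\in\mu+\mathcal V$ of the forms $\eta_{1/2}$ satisfies
$$\bar\partial\eta=\bar\partial\mu,\qquad\bar\partial^*_{3w_0/2}\,\eta=0,\qquad\int|\eta|^2e^{3w_0}\le(\lambda r)^Ce^{2\lambda b}.$$
By (12) in bidegree $(0,0)$, we have $\eta=\mu+\bar\partial V$ with $\int\psi^{-1-\epsilon}|V|^2e^{2w_0}\le(\lambda r)^Ce^{2\lambda b}$.

The weight $w_0$ has bounded oscillation on balls of radius $c/(\lambda\psi)$. Apply the interior Schauder estimates on such balls, first to $\eta$ and then to $V$. On $X_{r+b}$ we get the local bounds
$$|\eta|_{C^{1,1/2}}\le(\lambda\psi)^Ce^{\lambda b-3w_0/2},\qquad|V|_{C^{2,1/2}}\le(\lambda\psi)^Ce^{\lambda b-w_0}.$$
The polynomial factors are harmless, because
$$\lambda\psi\le\lambda r(1+w_0),\qquad\lambda b=(\lambda r)^{3/4}.\tag{13}$$
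In particular $|V|_{C^{2,1/2}}\le e^{-w_0/2}$ on $X_{r+4b}$.

Let $\Phi$ be the Riemannian exponential of the real vector field $V+\bar V$. It embeds $X_{r+5b}$, it changes $w_0$ by at most $1$, and its image contains $X_{r+6b}$. In the charts, the Beltrami form $\mu_+$ of the transported structure is given by
$$\mu_+\circ\Phi=(\bar\partial\Phi+\partial\Phi\,\mu)\big(\overline{\partial\Phi}+\overline{\bar\partial\Phi}\,\mu\big)^{-1}.$$
The right-hand side equals $\mu+\bar\partial V=\eta$, plus terms which are at least quadratic in $\mu$, $V$ and the first derivatives of $V$. No derivative is lost, and
$$|\mu_+|_{C^{1,1/2}}\le(\lambda\psi)^Ce^{2\lambda b-3w_0/2}.$$
The new weight is $\frac54\lambda(\psi-r-12b)=\frac54w_0-15\lambda b$. By (13), $\mu_+$ is $(\frac54\lambda,r+12b)$-small if $r_0$ is large enough. ∎

The form $\mu$ of Lemma 5 is $(1,r_0)$-small for large $r_0$. Apply Lemma 7 repeatedly, with
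$$\lambda_n=(5/4)^n,\qquad r_{n+1}=r_n\big(1+12(\lambda_nr_n)^{-1/4}\big).$$
If $r_0$ is large, then $r_n\le2r_0$ for all $n$. The $n$-th map $\Phi_n$ changes $\psi$ by at most $1/\lambda_n$. So the compositions $\Phi_n\circ\dots\circ\Phi_0$ are defined on $X_{3r_0}$. They converge there in $C^1$ to a map $\Phi_\infty$ which differs from the identity by $O(e^{-c|z|})$.

The Beltrami forms tend to $0$ on the image, so $\Phi_\infty\circ H^{-1}$ is holomorphic on $U'\setminus S$ near $S$. It extends continuously across $S$, hence holomorphically. It differs from $H^{-1}$ by a flat term, so its Taylor series along $S$ is $\hat H^{-1}$. Therefore $\hat H$ converges. ∎
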